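\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imaginary}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mQ}{\mathcal{Q}'}
\newcommand{\ob}{\bar 1}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A Chang--Gursky--Yang theorem for the $Q'$-curvature]{A Chang--Gursky--Yang theorem for the $Q'$-curvature in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

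\begin{abstract}
We prove that a closed embeddable CR three-manifold with positive CR Yamabe constant and positive total $Q'$-curvature carries a contact form whose scalar curvature and torsion satisfy $R>2|A|$. Among such contact forms, the measure $(R^2-4|A|^2)\,\theta\wedge d\theta$ can be prescribed arbitrarily up to a constant factor, and it determines $\theta$ up to scale. Under weaker CR invariant hypotheses we prove that the $P'$-operator is positive, which yields contact forms of constant $Q'$-curvature. Finally, we show that a positive CR Yamabe constant does not imply the existence of a pseudo-Einstein contact form of nonnegative scalar curvature. This answers a question of Case, Hsiao and Yang.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A CR structure determines its contact form only up to a positive factor, and one would like global invariants to tell when this freedom can be used to make the curvature positive. In dimension three the two basic invariants are the CR Yamabe constant and the total $Q'$-curvature. The main goal of this article is to show that their positivity produces a contact form whose scalar curvature dominates its torsion at every point.

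The model is four-dimensional conformal geometry. Consider a closed four-manifold with positive Yamabe constant and positive total $Q$-curvature. Gursky~\cite{Gursky} showed that its Paneitz operator is positive modulo constants, so that the variational method of Chang and Yang~\cite{ChangYang} gives a metric of constant $Q$-curvature. Chang, Gursky and Yang~\cite{CGY02} then proved that the conformal class contains a metric for which $\sigma_2$ of the Schouten tensor, and hence the Ricci curvature, is positive. A refinement of this result underlies their conformal sphere theorem~\cite{CGY03}. Gursky and Viaclovsky~\cite{GV} gave a second proof, and showed that the Paneitz operator remains positive when the total $Q$-curvature is allowed to be somewhat negative.

Let $M$ be a closed, connected, strictly pseudoconvex CR three-manifold. A contact form $\theta$ has a Tanaka--Webster scalar curvature $R$ and a torsion $A=A_{11}$. The roles of the Paneitz operator and the $Q$-curvature are played by the $P'$-operator, which acts on the space $\mP$ of CR pluriharmonic functions, and by the $Q'$-curvature~\cite{BFM,CY13,Hirachi14}. The CR Yamabe constant is
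\[ Y=\inf_\theta\ \Vol(\theta)^{-1/2}\int_M R\,\theta\wedge d\theta . \]
When $M$ is embeddable, work of Case and Yang~\cite{CY13,CY22} and of Takeuchi~\cite{Takeuchi} identifies the total $Q'$-curvature with
\begin{equation}\label{eq:totalQ}
\mQ=\min_\theta\int_M\bigl(R^2-4|A|^2\bigr)\,\theta\wedge d\theta .
\end{equation}
On the standard sphere, $Y^2=\mQ=16\pi^2$. Thus $R^2-4|A|^2$ is the counterpart of $\sigma_2$. We call $\theta$ \emph{admissible} if $R>2|A|$ everywhere. This is also the curvature hypothesis of the three-dimensional CR Lichnerowicz estimate~\cite{Chiu}.

Part of the four-dimensional program has been carried over. Case, Hsiao and Yang~\cite{CHY} found contact forms of constant $Q'$-curvature under the assumptions that $P'$ is positive and $\mQ<16\pi^2$. They verified these assumptions when some pseudo-Einstein contact form has positive scalar curvature, and asked whether a condition of this kind follows from $Y>0$. Case and Yang~\cite{CY22} proved a sphere theorem under the hypotheses $Y\geq0$ and $\mQ>0$ when all finite covers are embeddable. Their proof counts sheets of coverings and gives no pointwise information about the curvature. Fully nonlinear CR invariant equations have been studied in~\cite{BCM,LM}, but we know of no earlier general existence theorem for them on closed manifolds with positive Yamabe constant. Our main result is the CR version of the theorem in~\cite{CGY02}.

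\begin{thm}\label{thm:main}
Let $M$ be a closed embeddable strictly pseudoconvex CR three-manifold with $Y>0$ and $\mQ>0$. Then $M$ carries a smooth contact form with $R>2|A|$.
\end{thm}

The standard $S^1\times S^2$ has $Y>0$ and $\mQ=0$ and has no admissible contact form, so the hypothesis on $\mQ$ is sharp. Once there is one admissible contact form, all of them can be parametrized. Below, $\Gamma^{\beta}$ and $\Gamma^{2,\beta}$ are the Folland--Stein H\"older spaces, and $\beta>0$ is a small exponent depending on $M$.

\begin{thm}\label{thm:prescribe}
Let $\theta$ be an admissible contact form on a closed strictly pseudoconvex CR three-manifold $M$, and let $f\in\Gamma^{1/2}(M)$ be nonnegative and not identically zero. Then there are $c>0$ and $u\in\Gamma^{2,\beta}(M)$ such that $\hat\theta=e^{-u}\theta$ satisfies
\begin{equation}\label{eq:prescribe}
\bigl(\hat R^2-4|\hat A|^2\bigr)\,\hat\theta\wedge d\hat\theta=c^2f^2\,\theta\wedge d\theta,\qquad \hat R\geq0 .
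\end{equation}
The number $c$ is unique, and $u$ is unique up to an additive constant. The function $u$ is smooth on any open set where $f$ is smooth and positive. If $M$ is embeddable, then $c^2\int f^2\,\theta\wedge d\theta\geq\mQ$.
\end{thm}

In particular, admissible contact forms modulo scale are in bijection with smooth positive probability measures on $M$. Now let $\mathsf C$ be the Cartan tensor, which vanishes identically exactly when $M$ is locally spherical. The measure $|\mathsf C|\,\theta\wedge d\theta$ does not depend on $\theta$, so prescribing it singles out a contact form; compare~\cite{CGY03}.

\begin{cor}\label{cor:canonical}
Let $M$ be as in Theorem~\ref{thm:main} and not locally spherical. Then $M$ has exactly one contact form of unit volume and class $\Gamma^{2,\beta}$ such that $R\geq0$ and $R^2-4|A|^2$ is a positive constant multiple of $|\mathsf C|$. It is smooth where $\mathsf C\neq0$, and the constant is at least $\mQ/\int|\mathsf C|\,\theta\wedge d\theta$.
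\end{cor}

We also prove the CR version of the positivity theorems in~\cite{Gursky,GV}.

\begin{thm}\label{thm:pprime}
Let $M$ be a closed embeddable strictly pseudoconvex CR three-manifold with $Y\geq0$ and $\mQ\geq-2Y^2$. Then $\int_M h\,P'h>0$ for every nonconstant $h\in\mP$.
\end{thm}

Following~\cite{CHY}, write $\overline Q{}'$ for the orthogonal projection of $Q'$ to $\mP$.

\begin{cor}\label{cor:constant}
Let $M$ be as in Theorem~\ref{thm:pprime}, and suppose that it has a pseudo-Einstein contact form. Then the $II$-functional of~\cite{CHY} has a smooth minimizer, and $M$ has a pseudo-Einstein contact form for which $\overline Q{}'$ is constant. If $\mQ\leq0$, this contact form is unique up to scale.
\end{cor}

These results cannot be reduced to the pointwise hypothesis used in~\cite{CHY}, because the question asked there has a negative answer.

\begin{thm}\label{thm:example}
For every $\varepsilon>0$ there is a smooth, bounded, strictly convex domain in $\bC^2$ whose boundary has $Y>0$ and $\mQ>16\pi^2-\varepsilon$, and on whose boundary every pseudo-Einstein contact form has negative scalar curvature somewhere.
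\end{thm}

Two natural questions are not settled here. We do not know whether $R^2-4|A|^2$ can be made constant, nor whether $Y\geq0$ alone suffices in Theorem~\ref{thm:pprime}.

Let us describe the proofs. As in~\cite{GV}, we join a linear eigenvalue problem to the equation of interest. In our setting the path is
\[ \hat R=\bigl(\tau^2|\hat A|^2+c^2e^{2u}f^2\bigr)^{1/2},\qquad 0\leq\tau\leq2, \]
where both $u$ and $c$ are unknown. Formula~\eqref{eq:totalQ} keeps $c$ away from zero. The equations are concave, but they are elliptic only along the contact plane, so the classical Krylov--Safonov and Evans--Krylov theorems do not apply (see~\cite{Goffi} for a discussion). We obtain the a priori estimates from two blow-up arguments in the manner of Simon~\cite{Simon}, together with a Liouville theorem on the Heisenberg group for which we give a complete proof.

For Theorem~\ref{thm:pprime} we choose the contact form to suit the function $h$, by requiring that $R$ be proportional to $|\nabla_bh|^2$. This device is reminiscent of the modified scalar curvatures in~\cite{GL}. The only term of unknown sign in $\int h\,P'h$ is then controlled by the Cauchy--Schwarz inequality for the CR Paneitz operator.

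Section~\ref{sec:bg} fixes conventions and collects known results. Section~\ref{sec:pprime} treats the $P'$-operator. In Section~\ref{sec:solve} we derive Theorems~\ref{thm:main} and~\ref{thm:prescribe} from an a priori estimate, and Section~\ref{sec:examples} contains the examples. The last two sections supply the analysis: Section~\ref{sec:apriori} reduces the estimate to the Liouville theorem, which is proved in Section~\ref{sec:liouville}.

\section{Background from pseudohermitian geometry}\label{sec:bg}

We use the conventions of~\cite{CY22}, except for the normalization of $Y$. Components refer to a unitary frame $Z_1$ of $T^{1,0}M$. Subscripts denote Tanaka--Webster covariant derivatives, and the index $0$ refers to the Reeb field. Integrals are taken with respect to $\theta\wedge d\theta$. For real $u$ we put $\Delta_bu=u_{1\ob}+u_{\ob1}$ and $|\nabla_bu|^2=2|u_1|^2$. The commutation relations~\cite{Lee} are
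\begin{equation}\label{eq:commute}
u_{1\ob}-u_{\ob1}=iu_0,\qquad u_{01}-u_{10}=Au_{\ob},\qquad u_{11\ob}-u_{1\ob1}=iu_{10}+Ru_1 .
\end{equation}
If $\hat\theta=e^{-u}\theta$, then $\hat R=e^uR[u]$ and $|\hat A|=e^u|A[u]|$, where
\begin{equation}\label{eq:transform}
R[u]=R+2\Delta_bu-|\nabla_bu|^2,\qquad A[u]=A-iu_{11}-iu_1^2 .
\end{equation}
Since $\hat\theta\wedge d\hat\theta=e^{-2u}\theta\wedge d\theta$, equation~\eqref{eq:prescribe} is the case $\tau=2$, $\varphi=cf$ of
\begin{equation}\label{eq:path}
R[u]-\bigl(\tau^2|A[u]|^2+\varphi^2\bigr)^{1/2}=0 .
\end{equation}

Put $P_1u=u_{\ob11}+iAu_{\ob}$ and $W_1=R_1-iA_{11,\ob}$. Then $\mP$ is the kernel of $P_1$ on smooth real functions, and $\theta$ is pseudo-Einstein if $W_1=0$. The CR Paneitz operator and Hirachi's $Q$-curvature are
\[ P_4u=4(P_1u)_{,\ob},\qquad Q=-\tfrac43W_{1,\ob}. \]
Both are real, and $P_4$ is formally self-adjoint. For $\hat\theta=e^w\theta$ one has $e^{2w}\hat P_4=P_4$ and $e^{2w}\hat Q=Q+P_4w$. For $h\in\mP$,
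\begin{equation}\label{eq:defP}
P'h=4\Delta_b^2h-8\Imaginary(Ah_{\ob})_{,\ob}-4\Real(Rh_1)_{,\ob}+\tfrac83\Real(W_1h_{\ob})+Qh,
\end{equation}
and $\int h\,P'h$ does not depend on the contact form~\cite{CY13}. We rely on the following results; see~\cite{Takeuchi} and~\cite[Section~2]{CY22}.

\begin{thm}[Takeuchi; Case--Yang]\label{thm:known}
Let $M$ be closed and embeddable. Then $P_4\geq0$, and there is a contact form $\theta_Q$ with $Q=0$. For every contact form $\theta=e^w\theta_Q$,
\begin{equation}\label{eq:energy}
\int_M\bigl(R^2-4|A|^2\bigr)=\mQ+3\int_Mw\,P_4w .
\end{equation}
If $Y\geq0$, then $\mQ\leq16\pi^2$, with equality only for the standard sphere.
\end{thm}

The case $\tau=0$ of~\eqref{eq:path} is linear.

\begin{lem}\label{lem:eigen}
Suppose that $Y>0$, and let $f\geq0$ be smooth and not identically zero. Then $R[u]=cf$ for some $c>0$ and some $u\in C^\infty(M)$.
\end{lem}

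\begin{proof}
For $v=e^{-u/2}$ the equation reads $-4\Delta_bv+Rv=cfv$. The form $\int(4|\nabla_bv|^2+Rv^2)$ is coercive because $Y>0$. It therefore has a nonnegative minimizer subject to $\int fv^2=1$. This minimizer is smooth by subelliptic regularity and positive by the strong maximum principle~\cite{Bony,JL}.
\end{proof}

Local arguments take place on the Heisenberg group $\bH^1=\bR^2\times\bR$, with product
\[ (x,t)(y,s)=\bigl(x+y,\ t+s+\tfrac12x^TJy\bigr),\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}. \]
The fields $X_1=\partial_1-\frac12x_2\partial_t$, $X_2=\partial_2+\frac12x_1\partial_t$ and $T=\partial_t=[X_1,X_2]$ are left invariant. We write
\[ \nabla u=(X_1u,X_2u),\qquad D^2u=\tfrac12(X_iX_ju+X_jX_iu)_{i,j}, \]
and $\delta_r(x,t)=(rx,r^2t)$, $\rho=(|x|^4+t^2)^{1/4}$. A \emph{quadratic polynomial} will mean a linear combination of $1$, $x_i$, $x_ix_j$ and $t$.

The space $\Gamma^2$ consists of the functions whose horizontal derivatives of order at most two are continuous. The spaces $\Gamma^\beta$ and $\Gamma^{2,\beta}$ are defined using the Carnot--Carath\'eodory distance $d$. At a local minimum of a $\Gamma^2$ function one has $\nabla u=0$ and $D^2u\geq0$, as one sees by restricting to horizontal lines. Hence $\Gamma^2$ solutions of the equations below are viscosity solutions.

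Cover $M$ by finitely many relatively compact Darboux charts. In each of them $X_1,X_2$ span the contact plane, and $d(q,q')$ is locally comparable to $\rho(q^{-1}q')$. Write $Z_1=(e_1-ie_2)/\sqrt2$ with $e_i=\sum_jg_{ij}X_j$, and put $\tilde S=g(D^2u)g^T$. Modulo terms linear in $\nabla u$,
\[ \Delta_bu=\tr\tilde S,\qquad u_{11}=\tfrac12(\tilde S_{11}-\tilde S_{22})-i\tilde S_{12}. \]
When $\tilde S\geq0$, the last expression has modulus at most $\frac12\tr\tilde S$. This has two consequences. First,
\begin{equation}\label{eq:extremum}
\begin{aligned}
R[u]-2|A[u]|&\geq R-2|A|&&\text{at a minimum of $u$},\\
R[u]-2|A[u]|&\leq R-2|A|&&\text{at a maximum of $u$}.
\end{aligned}
\end{equation}
Second, for $0\leq\tau\leq2$ equation~\eqref{eq:path} has the local form $\mF(D^2u,\nabla u,q)=0$, where $\mF$ is concave in its first argument and
\begin{equation}\label{eq:elliptic}
\lambda\tr S'\leq\mF(S+S',p,q)-\mF(S,p,q)\leq\Lambda\tr S'\quad\text{for all $S'\geq0$}.
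\end{equation}
The constants $0<\lambda\leq\Lambda$ depend only on $\theta$ and the charts. Let $\mM^-(S)=\lambda\tr S_+-\Lambda\tr S_-$ be the corresponding Pucci operator.

\begin{lem}\label{lem:smp}
Let $v$ be a continuous viscosity solution of $\mM^-(D^2v)\leq K|\nabla v|$ on a connected open subset of $\bH^1$. If $v$ attains its minimum, then $v$ is constant.
\end{lem}

\begin{proof}
This is Bony's argument. Let $Z$ be the set where $v$ is minimal, and suppose that a Euclidean ball with center $q_0$ and radius $r$ touches $Z$ from outside at a single point $q_1$. If $q_1-q_0$ is not orthogonal to both $X_1(q_1)$ and $X_2(q_1)$, then for large $k$ the function $b=e^{-k|q-q_0|^2}-e^{-kr^2}$ satisfies $\mM^-(D^2b)>K|\nabla b|$ near $q_1$. For small $\delta>0$ the function $v-\delta b$ has a local minimum in this region, which is impossible. So $X_1$ and $X_2$ are tangent to $Z$ in the sense of~\cite[Th\'eor\`eme~2.1]{Bony}. By that theorem $Z$ is invariant under their flows, and Chow's theorem completes the proof.
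\end{proof}

Finally, we need the linear Schauder theory~\cite{BB,FS,Xu}. Let $\mL=a^{ij}X_iX_j+b^iX_i$ have coefficients in $\Gamma^\beta$, with $(a^{ij})$ symmetric and uniformly positive. Then, for $\Omega'\Subset\Omega$,
\begin{equation}\label{eq:schauder}
\|v\|_{\Gamma^{2,\beta}(\Omega')}\leq C\bigl(\|\mL v\|_{\Gamma^\beta(\Omega)}+\|v\|_{L^\infty(\Omega)}\bigr)
\end{equation}
for all $v\in\Gamma^{2,\beta}(\Omega)$. Moreover, $\Delta_b\colon\Gamma^{2,\beta}(M)\to\Gamma^\beta(M)$ is Fredholm of index zero.

\section{Positivity of the $P'$-operator}\label{sec:pprime}

We begin with two identities that hold for an arbitrary contact form. The first extends the integration by parts in~\cite[Proposition~4.9]{CY13}.

\begin{lem}\label{lem:identities}
For every contact form on a closed CR three-manifold and every $h\in\mP$,
\begin{gather}
\int_Mh\,P'h=\int_M\bigl(8|h_{1\ob}|^2+4R|h_1|^2+2Qh^2\bigr)=\int_M\bigl(4|h_{11}|^2+8R|h_1|^2+2Qh^2\bigr),\label{eq:id1}\\
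\int_Mh^2\,P_4(h^2)=16\int_M|h_1|^4 .\label{eq:id2}
\end{gather}
\end{lem}

\begin{proof}
Since $\frac83\int h\Real(W_1h_{\ob})=\int Qh^2$, formula~\eqref{eq:defP} gives
\[ \int h\,P'h=\int\bigl(4(\Delta_bh)^2+8\Imaginary(Ah_{\ob}^2)+4R|h_1|^2+2Qh^2\bigr). \]
Multiply $P_1h=0$ by $h_{\ob}$, integrate, and take real parts. As $2h_{\ob1}=\Delta_bh-ih_0$, the result is $4\int\Imaginary(Ah_{\ob}^2)=\int(h_0^2-(\Delta_bh)^2)$. This proves the first equality in~\eqref{eq:id1}.

Next, $P_1h=0$ and~\eqref{eq:commute} imply that $h_{1\ob1}=ih_{10}$, and hence that $h_{11\ob}=2h_{1\ob1}+Rh_1$. Multiplying by $h_{\ob}$ and integrating gives
\[ 2\int|h_{1\ob}|^2=\int\bigl(|h_{11}|^2+R|h_1|^2\bigr), \]
which proves the second equality.

Finally, $P_1(h^2)=4h_1h_{\ob1}+2h_{11}h_{\ob}$, so that $h_{\ob}P_1(h^2)=2(h_1h_{\ob}^2)_{,1}$. Therefore
\[ \int h^2P_4(h^2)=-8\int hh_{\ob}P_1(h^2)=-16\int h\,(h_1h_{\ob}^2)_{,1}=16\int|h_1|^4 .\qedhere \]
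\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pprime}]
Let $h\in\mP$ be nonconstant, and suppose first that $Y>0$. By Lemma~\ref{lem:eigen} with $f=|h_1|^2$, there is a contact form $\theta$ for which
\[ R=c|h_1|^2,\qquad c>0, \]
where both sides are computed with respect to $\theta$. We work with this contact form, and put $N=\int|h_1|^4$ and $\gamma=(\int R^2)^{1/2}$. Then $\int R|h_1|^2=\gamma\sqrt N$, and
\begin{equation}\label{eq:holder}
Y\leq\Vol(\theta)^{-1/2}\int R\leq\gamma .
\end{equation}

Write $\theta=e^w\theta_Q$, so that $Q=P_4w$. Since $P_4\geq0$, the Cauchy--Schwarz inequality and~\eqref{eq:id2} give
\[ \Bigl|\int Qh^2\Bigr|=\Bigl|\int h^2P_4w\Bigr|\leq4\sqrt N\Bigl(\int w\,P_4w\Bigr)^{1/2}. \]
Hence~\eqref{eq:id1} yields
\[ \int h\,P'h\geq8\sqrt N\Bigl[\gamma-\Bigl(\int w\,P_4w\Bigr)^{1/2}\Bigr]. \]
On the other hand, \eqref{eq:energy}, the hypothesis on $\mQ$ and~\eqref{eq:holder} give
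\[ 3\int w\,P_4w\leq\gamma^2+2Y^2-4\int|A|^2\leq3\gamma^2 . \]
Thus $\int h\,P'h\geq0$. Equality would force $A=0$ and $\gamma=Y$. Then $R$ would be a positive constant by~\eqref{eq:holder}, so $Q=0$, and~\eqref{eq:id1} would give $\int h\,P'h>0$ after all.

If $Y=0$, there is a contact form with $R=0$~\cite{JL}. Since $\mQ\geq0$, \eqref{eq:energy} shows that it has $A=0$, and hence $Q=0$. Therefore $\int h\,P'h=8\int|h_{1\ob}|^2\geq2\int(\Delta_bh)^2>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:constant}]
Fix a pseudo-Einstein contact form $\theta$. Then $P'1=0$, and the functional in question is
\[ II(w)=\int w\,P'w+2\int Q'w-\mQ\log\Bigl(\frac1{\Vol(\theta)}\int e^{2w}\Bigr),\qquad w\in\mP . \]
Its critical points are the $w$ for which $e^w\theta$ has constant $\overline Q{}'$. By~\cite[Theorem~1.1]{CHY}, a smooth minimizer exists if $M$ is embeddable, $\mQ<16\pi^2$, and the projection of $P'$ to $\mP$ is nonnegative with kernel $\bR$. Theorems~\ref{thm:pprime} and~\ref{thm:known} verify these conditions unless $M$ is the standard sphere, and that case is treated in~\cite{BFM}. If $\mQ\leq0$, then $II$ is strictly convex modulo constants, which gives uniqueness.
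\end{proof}

\section{Solving the fully nonlinear equation}\label{sec:solve}

This section depends on the following estimate, whose proof occupies Sections~\ref{sec:apriori} and~\ref{sec:liouville}.

\begin{prop}\label{prop:apriori}
Let $(M,\theta)$ be a closed pseudohermitian three-manifold. There is a $\beta\in(0,\frac12)$ with the following property. For each $K$ there is a $C$ such that every smooth solution of~\eqref{eq:path} with $0\leq\tau\leq2$, $\int u=0$ and $\|\varphi\|_{\Gamma^{1/2}}\leq K$ satisfies $\|u\|_{\Gamma^{2,\beta}}\leq C$.
\end{prop}

Higher regularity then follows from the linear theory.

\begin{lem}\label{lem:smooth}
A $\Gamma^{2,\beta}$ solution of~\eqref{eq:path} with $0\leq\tau\leq2$ is smooth on any open set where $\varphi$ is smooth and positive.
\end{lem}

\begin{proof}
On such a set the function $\mF$ is smooth. Let $V$ be a right-invariant field on $\bH^1$. Its flow consists of left translations, which commute with $X_1$ and $X_2$. Hence the difference quotients of $u$ along this flow satisfy linear equations $\mL v=g$ whose coefficients and right-hand sides are locally bounded in $\Gamma^\beta$. The quotients themselves are locally bounded, because $\nabla u$ and $Tu$ are continuous. By~\eqref{eq:schauder}, $Vu\in\Gamma^{2,\beta}_{\mathrm{loc}}$. Repeating the argument with the differentiated equation shows that $V_1\cdots V_ku\in\Gamma^{2,\beta}_{\mathrm{loc}}$ for all right-invariant fields $V_1,\dots,V_k$.
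\end{proof}

\begin{prop}\label{prop:exist}
Suppose that either
\begin{enumerate}
\item[(a)] $M$ is embeddable, $Y>0$ and $\mQ>0$; or
\item[(b)] $\theta$ is admissible.
\end{enumerate}
Then for every smooth $f>0$ there are $c>0$ and $u\in C^\infty(M)$ which solve~\eqref{eq:path} with $\tau=2$ and $\varphi=cf$.
\end{prop}

\begin{proof}
Let $I$ be the set of $\tau\in[0,2]$ for which~\eqref{eq:path} with $\varphi=cf$ has a smooth solution $(u,c)$ with $c>0$ and $\int u=0$. We have $Y>0$ in both cases, so $0\in I$ by Lemma~\ref{lem:eigen}.

We first bound $c$. Since $cf\leq R[u]$, integration of~\eqref{eq:transform} gives
\begin{equation}\label{eq:cupper}
c\int f\leq\int R .
\end{equation}
If $M$ is embeddable, then~\eqref{eq:energy} applied to $e^{-u}\theta$ gives
\begin{equation}\label{eq:clower}
c^2\int f^2=\int\bigl(R[u]^2-\tau^2|A[u]|^2\bigr)\geq\int\bigl(R[u]^2-4|A[u]|^2\bigr)\geq\mQ .
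\end{equation}
If $\theta$ is admissible, we evaluate the inequality $cf\geq R[u]-2|A[u]|$ at a minimum of $u$ and use~\eqref{eq:extremum} to obtain
\begin{equation}\label{eq:clower2}
c\max f\geq\min\bigl(R-2|A|\bigr)>0 .
\end{equation}
In either case $c$ stays in a compact subset of $(0,\infty)$. Proposition~\ref{prop:apriori}, the Arzel\`a--Ascoli theorem and Lemma~\ref{lem:smooth} now show that $I$ is closed.

To see that $I$ is open, regard the left side of~\eqref{eq:path} as a map from $\{u\in\Gamma^{2,\beta}:\int u=0\}\times(0,\infty)$ to $\Gamma^\beta$. Since $cf>0$, it is smooth in $(u,c,\tau)$. At a solution, its derivative in $(u,c)$ is
\[ (\dot u,\dot c)\mapsto\mL\dot u-\dot c\,\frac{cf^2}{R[u]}, \]
where $\mL$ is locally of the type considered in~\eqref{eq:schauder}. The same is true of every operator on the segment from $\mL$ to $\Delta_b$. These operators are therefore semi-Fredholm, and they all have index zero. So the derivative has index zero as well. If $(\dot u,\dot c)$ is in its kernel, evaluation at a maximum and at a minimum of $\dot u$ gives $\dot c=0$. Then $\dot u=0$ by Lemma~\ref{lem:smp}. The implicit function theorem and Lemma~\ref{lem:smooth} show that $I$ is open. Hence $2\in I$.
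\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply case (a) of Proposition~\ref{prop:exist} with $f=1$. The contact form $e^{-u}\theta$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prescribe}]
Choose smooth functions $f_k>0$ which are bounded in $\Gamma^{1/2}$ and converge uniformly to $f$. Let $(u_k,c_k)$ be the solutions given by case (b) of Proposition~\ref{prop:exist}. By~\eqref{eq:cupper}, \eqref{eq:clower2} and Proposition~\ref{prop:apriori}, a subsequence converges in $\Gamma^2\times\bR$ to a solution $(u,c)$ with $u\in\Gamma^{2,\beta}$ and $c>0$. The smoothness assertion is Lemma~\ref{lem:smooth}, and the inequality involving $\mQ$ is the limit of~\eqref{eq:clower}.

Suppose that $(u,c)$ and $(u',c')$ are two solutions with $c\geq c'$. Then $u$ is a subsolution of the equation solved by $u'$. By~\eqref{eq:elliptic}, the function $v=u'-u$ satisfies $\mM^-(D^2v)\leq K|\nabla v|$ in each chart, for some $K$. Lemma~\ref{lem:smp} shows that $v$ is constant. It follows that $cf=c'f$, so $c=c'$.
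\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:canonical}]
The tensor $\mathsf C$ is smooth, so $f=|\mathsf C|^{1/2}$ belongs to $\Gamma^{1/2}$ and is smooth where it is positive. Apply Theorems~\ref{thm:main} and~\ref{thm:prescribe}, and normalize the volume.
\end{proof}

\section{Examples}\label{sec:examples}

We first construct the domains in Theorem~\ref{thm:example}. They are complete circular domains which are $C^2$-close to the ball.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $g_0$ be the Fubini--Study metric on $\bC P^1$ with curvature $2$ and area $2\pi$. Choose a radial function $\chi\in C^\infty_c(\bR^2)$ with $\Delta\chi(0)=-7$ and $\Delta\chi\leq1$. This is possible because the only constraint on a radial, compactly supported Laplacian is that its integral vanish. In normal coordinates at a point put $\phi=\delta^2\chi(x/\delta)+c_\delta$, where the constant $c_\delta$ is chosen so that $g=e^{2\phi}g_0$ has area $2\pi$. The Gauss curvature of $g$ is
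\[ K=2-(\Delta\chi)(x/\delta)+O(\delta^2). \]
So for small $\delta$ we have $K>0$ and $\max K>8$, while $\int(K-2)^2\to0$ as $\delta\to0$.

Let $\psi$ be the solution of $\Delta_{g_0}\psi=2(e^{2\phi}-1)$ with mean zero, and let
\[ M=\bigl\{z\in\bC^2\setminus\{0\}:|z|^2e^{\psi([z])}=1\bigr\}. \]
Since $\phi\to0$ in $C^1$, we have $\psi\to0$ in $C^2$. Thus $M$ bounds a strictly convex domain for small $\delta$. Let $\theta$ be the contact form whose Reeb field generates the circle action. Then $d\theta$ is the pullback of the area form of $g$, and $A=0$, $R=K$, $\Vol(\theta)=4\pi^2$. In particular $Y>0$. On invariant functions $\Delta_b=\Delta_g$ and $P_4=\Delta_g^2$. Also $Q=-\frac23\Delta_gK$.

Suppose that $\hat\theta=e^w\theta$ is pseudo-Einstein. Then $\hat Q=0$, so $P_4w=\frac23\Delta_gK$. The average $\bar w$ of $w$ over the circle action satisfies the same equation, whence
\[ \Delta_g\bar w=\tfrac23(K-2). \]
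By~\eqref{eq:transform}, the average of $e^w\hat R$ over an orbit is at most
\[ K-2\Delta_g\bar w=\tfrac13(8-K). \]
This is negative over a point where $K>8$.

Finally, apply~\eqref{eq:energy} with $\theta_Q=e^{\bar w}\theta$ to get
\[ \mQ=\int_MK^2-3\int_M(\Delta_g\bar w)^2=16\pi^2-\frac13\int_M(K-2)^2 . \]
The right side tends to $16\pi^2$ as $\delta\to0$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} fails when $\mQ=0$. Let $\theta_0$ be the flat contact form on $\bH^1$, and let $e^{-2u}\theta_0$ be its pullback under the CR inversion. This form is again flat, so~\eqref{eq:transform} gives $\Delta_bu=|\nabla_bu|^2$ and $u_{11}=-2u_1^2$. Hence $R[u]=2|u_1|^2$ and $A[u]=iu_1^2$. The contact form $e^{-u}\theta_0$ is pseudo-Einstein and descends to the quotient $S^1\times S^2$ of $\bH^1\setminus\{0\}$ by a dilation~\cite[Section~5]{CHY}. This quotient is embeddable, and the contact form satisfies $R=2|A|\not\equiv0$. So $Y>0$ and $\mQ=0$, and~\eqref{eq:extremum} shows that no contact form is admissible.
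\end{remark}

\begin{remark}
The hypothesis $Y\geq0$ cannot be dropped from Theorem~\ref{thm:pprime}. The cone over a smooth plane curve of degree $n$ contains a circle bundle with $A=0$ and $R=3-n$, so that $\mQ\geq0$. If $F$ is a linear coordinate and $h=\Real F$, then~\eqref{eq:id1} gives $\int h\,P'h=(5-n)\int|F|^2$. This is negative for $n\geq6$.
\end{remark}

\section{The a priori estimate}\label{sec:apriori}

Let $\mC$ be the set of concave functions $F$ on symmetric $2\times2$ matrices which satisfy $F(0)=0$ and the ellipticity condition~\eqref{eq:elliptic}. This set is compact under locally uniform convergence. In Section~\ref{sec:liouville} we prove the following result.

\begin{prop}\label{prop:liouville}
There is an $\alpha=\alpha(\lambda,\Lambda)>0$ with the following property. Let $F\in\mC$, and let $u$ be a continuous viscosity solution of $F(D^2u)=0$ on $\bH^1$ such that $|u|\leq C(1+\rho^{2+\beta})$ for some $\beta<\alpha$. Then $u$ is a quadratic polynomial.
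\end{prop}

Fix $0<\beta<\min\{\alpha,\frac12\}$. We need a second Liouville theorem, for the equation obtained from~\eqref{eq:path} by freezing the coefficients.

\begin{lem}\label{lem:flat}
Let $e_1,e_2$ be linearly independent constant combinations of $X_1,X_2$, let $Z=(e_1-ie_2)/\sqrt2$, and let $0\leq\tau\leq2$. Suppose that $U\in\Gamma^2(\bH^1)$ solves
\begin{equation}\label{eq:flat}
2(e_1^2+e_2^2)U-(e_1U)^2-(e_2U)^2=\tau\bigl|Z^2U+(ZU)^2\bigr|,
\end{equation}
and that $\nabla U$, the $X_iX_jU$ and the $\beta$-H\"older seminorms of the $X_iX_jU$ are bounded. Then $U$ is constant.
\end{lem}

\begin{proof}
Fix $s\in\bR$ and put $v=U(x,t+s)-U(x,t)$. Since $\nabla U$ is bounded, so is $v$. Translate $U$ on the left along a minimizing sequence for $v$, subtract constants, and pass to a limit in $\Gamma^2_{\mathrm{loc}}$. We obtain a solution $U'$ with the same bounds whose difference $v'$ attains the minimum value $\inf v$.

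The function $v'$ is a difference of two solutions with bounded gradient, so Lemma~\ref{lem:smp} shows that $v'\equiv\inf v$. Hence $U'(0,ns)-U'(0,0)=n\inf v$ for all $n\geq1$. The left side is $O(\sqrt n)$, because $\nabla U'$ is bounded. Thus $\inf v=0$.

As $s$ was arbitrary and of either sign, $U$ does not depend on $t$. Now~\eqref{eq:flat} shows that $e^{-U/2}$ is a positive superharmonic function on a Euclidean plane. It is therefore constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Choose finitely many smooth horizontal vector fields $L_a$ on $M$ which span the contact plane at each point. For a solution $u$ put
\[ \ell^{-1}=1+\max_a\|L_au\|_\infty+\max_{a,b}\|L_aL_bu\|_\infty^{1/2},\qquad m=\max_{a,b}\,[L_aL_bu]_\beta, \]
where $[\,\cdot\,]_\beta$ is the H\"older seminorm. It suffices to bound $\ell^{-1}$ and $m$. In a chart, the $X_i$ and the $L_a$ are smooth combinations of each other. So at points $q,q'$ of the chart, with $d'=d(q,q')$,
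\begin{equation}\label{eq:chart}
\begin{gathered}
|\nabla u|\leq C\ell^{-1},\qquad|X_iX_ju|\leq C\ell^{-2},\qquad|\nabla u(q)-\nabla u(q')|\leq C\ell^{-2}d',\\
|X_iX_ju(q)-X_iX_ju(q')|\leq C\bigl(m\,d'^{\,\beta}+\ell^{-2}d'\bigr).
\end{gathered}
\end{equation}
By~\eqref{eq:transform} and the bound on $\varphi$, it follows that
\begin{equation}\label{eq:freeze}
\bigl|\mF(D^2u(q'),\nabla u(q),q)\bigr|\leq C\bigl(\ell^{-3}d'+d'^{\,1/2}\bigr).
\end{equation}
Both steps below argue by contradiction along a sequence of solutions. We suppress the index and pass to subsequences freely.

\emph{Step 1: $m\leq C\ell^{-2-\beta}$.} Suppose that $m\ell^{2+\beta}\to\infty$. Choose $q,q_1$ and $a,b$ with
\[ |L_aL_bu(q)-L_aL_bu(q_1)|\geq\tfrac12mr^\beta,\qquad r=d(q,q_1)>0 . \]
Then $mr^\beta\leq4\ell^{-2}$, so $r/\ell\to0$. We may assume that $q$ and $q_1$ converge to an interior point of a chart. Since $\ell^{-2}r=o(mr^\beta)$, some $X_iX_ju$ differs at $q$ and $q_1$ by at least a fixed multiple of $mr^\beta$.

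Let $\Pi$ be the quadratic polynomial whose horizontal derivatives of order at most two at $0$ equal those of $u$ at $q$. Put
\[ U(z)=\frac{u(q\,\delta_rz)-\Pi(\delta_rz)}{mr^{2+\beta}} . \]
The functions $U$, $X_iU$ and $X_iX_jU$ vanish at $0$. By~\eqref{eq:chart}, $[X_iX_jU]_\beta\leq C$ on balls which exhaust $\bH^1$. Integrating along horizontal paths gives $|U|\leq C\rho^{2+\beta}$. So $U$ converges in $\Gamma^2_{\mathrm{loc}}$ to a function $U_\infty$ with this growth. By the choice of $q_1$, some $X_iX_jU_\infty$ is not constant.

The function
\[ F(S)=\frac1{mr^\beta}\,\mF\bigl(D^2u(q)+mr^\beta S,\nabla u(q),q\bigr) \]
belongs to $\mC$, and we may assume that it converges to some $F_\infty\in\mC$. By~\eqref{eq:freeze}, on each compact set
\[ |F(D^2U)|\leq C\,\frac{\ell^{-3}r+r^{1/2}}{mr^\beta}=C\,\frac{(r/\ell)^{1-\beta}}{m\ell^{2+\beta}}+C\,\frac{r^{1/2-\beta}}m\longrightarrow0 . \]
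Hence $F_\infty(D^2U_\infty)=0$. This contradicts Proposition~\ref{prop:liouville}.

\emph{Step 2: $\ell^{-1}\leq C$.} Suppose that $\ell\to0$. Choose a point $q$ at which one of the numbers $|L_au|$, $|L_aL_bu|^{1/2}$ is at least $1/(3\ell)$, and put $U(z)=u(q\,\delta_\ell z)-u(q)$. By~\eqref{eq:chart} and Step~1, the quantities $\nabla U$, $X_iX_jU$ and $[X_iX_jU]_\beta$ are uniformly bounded on balls which exhaust $\bH^1$. Thus $U$ converges in $\Gamma^2_{\mathrm{loc}}$, and the limit is not constant by the choice of $q$.

Multiply~\eqref{eq:path} by $\ell^2$. The terms $R$, $A$, $\varphi$ and all terms linear in $\nabla u$ disappear in the limit. So the limit solves~\eqref{eq:flat}, which contradicts Lemma~\ref{lem:flat}.
\end{proof}

\section{A Liouville theorem on the Heisenberg group}\label{sec:liouville}

It remains to prove Proposition~\ref{prop:liouville}. Throughout this section, a \emph{solution} is a continuous viscosity solution of $F(D^2u)=0$ with $F\in\mC$. Unless stated otherwise, constants depend only on $\lambda$ and $\Lambda$. We write $B_r$ for the Euclidean ball of radius $r$ about $0$.

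The main point is that an entire solution of quadratic growth is concave in $t$. We prove this by Bernstein's method. Our weighting of the vertical derivative is modeled on~\cite{BG}, and the rotating test direction in Lemma~\ref{lem:key} is an instance of Krylov's quasiderivatives~\cite{Krylov}.

The computations are performed on smooth solutions of
\begin{equation}\label{eq:reg}
F(D^2u)+\varepsilon T^2u=0,\qquad F\in\mC\cap C^\infty,\quad\varepsilon>0 .
\end{equation}

\begin{lem}\label{lem:approx}
Let $u$ be a solution near a closed Euclidean ball $\overline B$. Then $u$ is a locally uniform limit in $B$ of smooth functions $u_k$ which solve equations of the form~\eqref{eq:reg} with $\varepsilon_k\to0$ and satisfy $|u_k|\leq\max_{\overline B}|u|$.
\end{lem}

\begin{proof}
Let $F_k\in\mC$ be obtained by mollifying $F$ and subtracting a constant. Let $\sigma$ be the matrix with columns $X_1,X_2$. Then $D^2u=\sigma^T(\partial^2u)\sigma$, where $\partial^2u$ is the Euclidean Hessian. Since $\sigma$ is Lipschitz, the original and the regularized equations satisfy the structure condition (3.14) of~\cite{CIL}. Adding $\delta|x|^2$ to a subsolution makes it strict. So the comparison principle holds for all of these equations~\cite[Section~5.C]{CIL}.

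Affine functions solve all of the equations. Since $B$ is strictly convex, they provide barriers at each boundary point which do not depend on $k$. Perron's method gives solutions $u_k$ of the regularized equations with $u_k=u$ on $\partial B$. These equations are concave and uniformly elliptic, so $u_k$ is smooth in $B$ by~\cite[Theorems~6.6 and~8.1]{CC} and Schauder theory. The upper and lower half-relaxed limits of $u_k$ are a subsolution and a supersolution of $F(D^2u)=0$, and they agree with $u$ on $\partial B$. By comparison, both equal $u$.
\end{proof}

Let $u$ solve~\eqref{eq:reg}. Put $a^{ij}=\frac{\partial F}{\partial S_{ij}}(D^2u)$, a symmetric matrix with eigenvalues in $[\lambda,\Lambda]$, and let
\[ \mL=a^{ij}X_iX_j+\varepsilon T^2,\qquad E=|D^2u|+|\nabla Tu| . \]
For $\xi=(y,s)$, let $X_\xi$ and $V_\xi$ be the left- and right-invariant fields which equal $\xi$ at the origin. Define
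\[ \mu_r=\max\bigl\{X_{(ry,r^2s)}^2u:|y|^2+s^2\leq1\bigr\}\geq0 . \]

\begin{lem}\label{lem:key}
Let $0<r\leq1$. Suppose that a smooth function $\psi$ touches $\mu_r$ from above at a point where $\mu_r>0$. Then, at this point,
\[ \mu_r\leq C\bigl(r^2\mL\psi+r|\nabla\psi|+r^2E\bigr). \]
\end{lem}

\begin{proof}
The class of equations~\eqref{eq:reg} is invariant under left translations and dilations. So we may assume that $r=1$ and that the point is the origin. Write $\mu=\mu_1$, and let
\[ H(\xi,\eta)=\tfrac12(V_\xi V_\eta+V_\eta V_\xi)u . \]
Right-invariant fields commute with $X_1$, $X_2$ and $T$. Differentiating~\eqref{eq:reg} twice along $V_\xi$ and using concavity gives $(\mL H)(\xi,\xi)\geq0$ for each fixed $\xi$.

The integral curves of $X_\xi$ and $V_\xi$ are straight lines traversed at constant speed. Hence $X_\xi^2u$ and $V_\xi^2u$ are values of the Euclidean Hessian. At the point $(x,t)$, the field $V_{(y,s)}$ agrees with $X_{(y,s-x^TJy)}$. Therefore
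\begin{equation}\label{eq:HN}
H\bigl((y,s),(y,s)\bigr)\leq\mu\,\bigl(|y|^2+(s-x^TJy)^2\bigr)\quad\text{at $(x,t)$}.
\end{equation}

Let $\xi=(y,s)$ be a unit eigenvector of $H(0)$ with eigenvalue $\mu(0)$. At the origin we have $\mu y=(D^2u)y+s\nabla Tu$ and $H(\xi,\xi)=\mu$, so
\begin{equation}\label{eq:eigvec}
\mu|y|\leq E,\qquad s^2T^2u\leq\mu+2E .
\end{equation}
For a small $\delta>0$, let $\Theta=\delta sJ^Ta(0)^{-1}$, so that $a^{ij}\Theta_{kj}=\delta sJ_{ik}$ at the origin. Define
\begin{gather*}
\xi(x)=(y+\Theta x,\,s),\qquad G=H(\xi(x),\xi(x)),\\
N=|y+\Theta x|^2+\bigl(s-x^TJ(y+\Theta x)\bigr)^2 .
\end{gather*}
By~\eqref{eq:HN}, $G-\psi N$ has a local maximum at the origin. Since $N(0)=1$, $|\nabla N(0)|\leq C$ and $TN=0$, we get
\begin{equation}\label{eq:max}
\mL\psi+C|\nabla\psi|\geq\mL G-\mu\,\mL N\quad\text{at $0$}.
\end{equation}

The quadratic part of $N$ is $|\Theta x|^2+(x^TJy)^2-2s\,x^TJ\Theta x$. Since $s^2=1-|y|^2$, we can fix $\delta$ so small that
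\[ \mL N(0)\leq C\delta^2+C|y|^2-8\delta s^2\leq-7\delta+C|y| . \]

Next, let $\epsilon_1,\epsilon_2$ be the standard basis of $\bR^2\times\{0\}$. The horizontal block of $H(0)$ is $D^2u(0)$. So at the origin
\[ \mL G\geq(\mL H)(\xi,\xi)+4\delta s\bigl[(X_1H)(\xi,\epsilon_2)-(X_2H)(\xi,\epsilon_1)\bigr]-CE . \]
At the origin, $X_i$ may be replaced here by $V_i=V_{\epsilon_i}$. Because $[V_1,V_2]=-T$, the bracket equals
\[ [V_1,V_2]V_\xi u+\tfrac12\bigl(V_1[V_\xi,V_2]-V_2[V_\xi,V_1]\bigr)u=-sT^2u-\tfrac32\,y\cdot\nabla Tu . \]
By~\eqref{eq:eigvec}, it follows that $\mL G\geq-4\delta\mu-CE$ and $-\mu\,\mL N\geq7\delta\mu-CE$. Substituting in~\eqref{eq:max} gives $\mL\psi+C|\nabla\psi|\geq3\delta\mu-CE$.
\end{proof}

\begin{lem}\label{lem:interior}
Let $u$ be a solution near $\overline{B_1}$ with $|u|\leq1$ on $\overline{B_1}$. Then, in $B_{1/2}$:
\begin{enumerate}
\item[(i)] $u$ has Euclidean Lipschitz constant at most $C$;
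\item[(ii)] $u-Ct^2$ is concave in $t$;
\item[(iii)] $|u-l|\leq C\rho^2$ for some affine function $l$ of $x$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:approx}, we may assume that $u$ is a smooth solution of~\eqref{eq:reg} in $B_1$ with $\varepsilon\leq1$. Put $v=Tu$. Concavity and $F(0)=0$ give $\mL u\leq0$. Differentiating the equation gives
\[ \mL v=0,\qquad\mL X_ku=2a^{ij}J_{jk}X_iv . \]
Note also that $\sum_k|\nabla X_ku|^2=|D^2u|^2+\frac12v^2$.

\emph{First derivatives.} Let $\eta\in C_c^\infty(B_1)$ satisfy $0\leq\eta\leq1$ and $\eta=1$ on $\overline{B_{3/4}}$. The Cauchy--Schwarz inequality for the principal part of $\mL$ gives
\begin{align*}
\mL(\eta^4v^2)&\geq\lambda\eta^4|\nabla v|^2-C\eta^2v^2,\\
\mL(\eta^2|\nabla u|^2)&\geq\tfrac\lambda2\eta^2v^2-C|\nabla u|^2-C\eta^2|\nabla u||\nabla v|,\\
\mL\bigl((1-u)^2\bigr)&\geq2\lambda|\nabla u|^2 .
\end{align*}
If we choose first $K_1$ and then $K_2$ large, the function $\eta^4v^2+K_1\eta^2|\nabla u|^2+K_2(1-u)^2$ is a subsolution of $\mL$. By the maximum principle it is at most $4K_2$. So $W=v^2+|\nabla u|^2$ is bounded on $\overline{B_{3/4}}$, which proves (i). On this ball we then have
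\begin{equation}\label{eq:W}
\mL W\geq\tfrac\lambda2E^2-C,\qquad|\nabla W|\leq C(1+E).
\end{equation}

\emph{Second derivatives.} Let $n\geq1$ be a large number, and put $r(q)=(\frac34-|q|)/(2n)$. Let $\mu_*$ be the maximum of $\mu_{r(q)}(q)$ over $\overline{B_{3/4}}$, attained at $q_0$. We want to bound $\mu_*$, so we may assume that $\mu_*>\max W$. Then $r=r(q_0)>0$.

On the Euclidean ball $B'$ of radius $nr$ about $q_0$ we have $r(q)\geq r/2$. The function $\mu_r$ is nondecreasing in $r$ and satisfies $\mu_r\leq16\mu_{r/2}$. Hence $\mu_r\leq16\mu_*$ on $B'$. Let $\phi=|q-q_0|^2/(nr)^2$. On $B'$,
\[ r|\nabla\phi|+r^2|\mL\phi|\leq C/n . \]
The function $\mu_r+W-18\mu_*\phi$ is at least $\mu_*$ at $q_0$ and is negative on $\partial B'$. So it has an interior maximum, at which $\mu_r\geq\mu_*-\max W>0$. Apply Lemma~\ref{lem:key} there, with $\psi$ equal to $18\mu_*\phi-W$ plus a constant. By~\eqref{eq:W},
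\[ \mu_*-\max W\leq C\Bigl(\frac{C\mu_*}n-\frac\lambda2(rE)^2+CrE+C\Bigr)\leq\frac{C\mu_*}n+C . \]
The constants do not depend on $n$. Fixing $n$ large gives $\mu_*\leq C$.

It follows that $X_\xi^2u\leq C|\xi|^2$ on $B_{1/2}$, which proves (ii). In particular $D^2u\leq C$ and $F(D^2u)=-\varepsilon T^2u\geq-C$. By ellipticity, $|D^2u|\leq C$. Taylor's formula along the horizontal segment from $0$ to $(x,0)$, together with $|Tu|\leq C$, now gives (iii).
\end{proof}

\begin{lem}\label{lem:quadratic}
An entire solution with $|u|\leq C_0(1+\rho^2)$ is a quadratic polynomial.
\end{lem}

\begin{proof}
In this proof constants may depend on $C_0$. Apply Lemma~\ref{lem:interior} to a fixed multiple of $u_r=r^{-2}u\circ\delta_r$, for all $r\geq1$. We find that $|Tu|\leq C$ and $|\nabla u|\leq C(1+\rho)$ almost everywhere, and that $T^2u\leq Cr^{-2}$ on $\delta_rB_{1/2}$. Letting $r\to\infty$ shows that $u$ is concave in $t$. So the limits
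\[ \kappa_\pm=\lim_{t\to\pm\infty}u(x,t)/t \]
exist. The segment from $(0,t)$ to $(x,t)$ is horizontal, so $u(x,t)-u(0,t)=O(|t|^{1/2})$ for fixed $x$ and large $|t|$. Hence $\kappa_\pm$ do not depend on $x$, and $\kappa_+\leq Tu\leq\kappa_-$.

By Lemma~\ref{lem:interior}(i), the functions $u_r$ converge locally uniformly along a sequence $r\to\infty$ to an entire solution $U$. It satisfies $U(0,t)=\kappa_\pm t$ for $\pm t\geq0$. The function $v=U(x,t+1)-U(x,t)$ therefore satisfies
\[ v\geq\kappa_+,\qquad v(0,0)=\kappa_+,\qquad v(0,-1)=\kappa_- . \]
Approximate $U$ on a large ball as in Lemma~\ref{lem:approx}. The corresponding differences $v_k$ satisfy $\mM^-(D^2v_k)+\varepsilon_kT^2v_k\leq0$. So $\mM^-(D^2v)\leq0$ in the viscosity sense, and Lemma~\ref{lem:smp} gives $\kappa_+=\kappa_-$.

Consequently $u=\kappa_+t+w(x)$, where $w$ is a viscosity solution of $F(\partial^2w)=0$ on $\bR^2$ with quadratic growth. The Euclidean Evans--Krylov estimate~\cite[Theorem~6.6]{CC}, applied on large balls, shows that $w$ is a polynomial of degree at most two.
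\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:liouville}]
We use an improvement of flatness argument, as in~\cite{CC}. We claim that there is an $r\in(0,\frac12)$ with the following property. If $u$ is a solution on $\{\rho<2\}$ with $|u|\leq1$, then there is a quadratic polynomial $\Pi$ such that
\begin{equation}\label{eq:improve}
F(D^2\Pi)=0\qquad\text{and}\qquad|u-\Pi|\leq\tfrac12r^2\ \text{ on }\{\rho<2r\}.
\end{equation}

If not, there are counterexamples $(u_k,F_k)$ with $r=r_k\to0$. Note that $\overline{B_1}\subset\{\rho\leq1\}$. Let $l_k$ be given by Lemma~\ref{lem:interior}(iii). The functions
\[ U_k=r_k^{-2}(u_k-l_k)\circ\delta_{r_k} \]
solve $F_k(D^2U_k)=0$ and satisfy $|U_k|\leq C\rho^2$ on sets which exhaust $\bH^1$. By Lemma~\ref{lem:interior}(i), we may assume that $U_k\to U$ and $F_k\to F$ locally uniformly. Lemma~\ref{lem:quadratic} shows that $U$ is a quadratic polynomial, and $F(D^2U)=0$. By ellipticity there are numbers $c_k\to0$ with $F_k(D^2U+2c_kI)=0$. Then
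\[ \Pi=l_k+r_k^2\,(U+c_k|x|^2)\circ\delta_{1/r_k} \]
satisfies~\eqref{eq:improve} for large $k$. This contradiction proves the claim.

The function $2r^{-2}(u-\Pi)\circ\delta_r$ again satisfies the hypotheses of the claim, with $F$ replaced by $S\mapsto2F(D^2\Pi+\frac12S)$. So the claim can be iterated. Define $\alpha$ by $r^{-\alpha}=2$, let $u$ be as in the proposition, and fix $s\geq1$. Apply the claim $n$ times to $u\circ\delta_{sr^{-n}}$, normalized by its bound $C(sr^{-n})^{2+\beta}$. This gives a quadratic polynomial $\Pi_n$ with
\[ |u-\Pi_n|\leq C(sr^{-n})^{2+\beta}\bigl(\tfrac12r^2\bigr)^n=Cs^{2+\beta}r^{n(\alpha-\beta)}\quad\text{on }\{\rho<2s\}. \]
The right side tends to zero as $n\to\infty$. The quadratic polynomials form a finite-dimensional space, so $u$ is one of them on $\{\rho<2s\}$. Since $s$ was arbitrary, the proof is complete.
\end{proof}

\end{document}
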